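\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\vp}{\varphi}

\begin{document}
\title{Completeness of superintegrability of arbitrary order on the two-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find all analytic potentials on the real 2-sphere for which the classical Hamiltonian $H=J_1^2+J_2^2+J_3^2+V$ has two further constants of the motion, polynomial in the momenta and of any order. No separation of variables is assumed, and $V$ may be multivalued. The answer consists of two explicit separable families and the tetrahedral, octahedral and icosahedral Calogero--Moser potentials. On the complex 2-sphere we solve the same problem under a growth condition along null lines, and one more family appears. Two examples show that this condition cannot be dropped.
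\end{abstract}

\section{Introduction}

A classical system with two degrees of freedom is {\it superintegrable} if it has three functionally independent constants of the motion that are polynomial in the momenta. Kalnins, Kress, Pogosyan and Miller \cite{KKPM} found all such systems with second order constants on the complex Euclidean plane and on the complex sphere $x^2+y^2+z^2=1$. On the sphere the Hamiltonian is
\[
H=J^2+V,\qquad J^2=J_1^2+J_2^2+J_3^2,
\]
where the $J_i$ are the angular momenta, and their list consists of nine potentials {\bf [S1]}--{\bf [S9]}. The second order theory has since been extended to other surfaces and to higher dimensions \cite{KKM,CK,KSV}.

Less is known when the order is arbitrary; see the review \cite{MPW}. Systems that separate in polar coordinates are studied in \cite{OP,GK,GG,EWY}. They include the families of \cite{TTW,PW} and their spherical analogues. Non-separable examples on the sphere come from the angular parts of Calogero--Moser systems \cite{HNY,HLNS}. To our knowledge, every earlier classification on the sphere assumes either a bound on the order or separation of variables.

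Here we drop both assumptions and ask which analytic potentials on the sphere are superintegrable. We answer this completely on the real sphere. On the complex sphere we show that $V$ is algebraic, and that its singularities along all null lines but one are weaker than a simple pole. We classify the potentials that have no exceptional line. Those that have one are not classified here, and we do not treat the plane.

The method is to continue $V$ into the complex domain and study scaling limits at its singularities. It uses a lemma of Ziglin \cite{ZIG} and perturbation integrals of Poincar\'e--Melnikov type. The proof of algebraicity starts from the algebraic dependence of any four constants; compare Matveev \cite{MAT}. The examples are constructed by coupling constant metamorphosis \cite{HGDR} and by contraction \cite{KMP}.

\section{Superintegrable potentials in $S_{2,C}$}

Besides spherical coordinates $\theta,\vp$ we use null coordinates $\xi,\eta$:
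\begin{equation}\label{null}
r=(x,y,z)=\frac{(1-\xi\eta,\ i(1+\xi\eta),\ \xi+\eta)}{\xi-\eta}.
\end{equation}
With $u=\xi+\eta$ and $v=\xi-\eta$ we have $J^2=v^2p_\xi p_\eta=v^2(p_u^2-p_v^2)$. Identifying $r$ with $-r$ maps the sphere onto the complement of the conic $Q=\{r\cdot r=0\}$ in $\PP^2$. This conic corresponds to $v=0$. Geodesics become lines. The {\it null lines} are the tangents $\ell_e$ to $Q$, given by $\xi=e$ or $\eta=e$, where $e\in Q\cong\PP^1$.

The {\it exponents} of an algebraic function along a curve $n=0$ are the powers of $n$ that occur in the Puiseux expansions of its branches. Let $k_e\ge0$ be the least number such that all exponents of $V$ along $\ell_e$ are at least $-k_e$. We call $V$ {\it tame} if $k_e<1$ for every $e$. Potentials and constants are initially given only on some open set, and we ignore additive constants in $V$.

\begin{theorem}
{\rm (a)} Every holomorphic superintegrable potential on the complex sphere is algebraic and satisfies $\sum_e\min(k_e,1)<2$.

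{\rm (b)} Up to complex orthogonal transformations, the tame superintegrable potentials are exactly {\bf [T1]}--{\bf [T4]} below.

{\rm (c)} A real analytic potential on a domain in the real sphere is superintegrable if and only if, after a real rotation, it is one of {\bf [T1]}, {\bf [T2]}, {\bf [T3]}.
\end{theorem}

In the first two families either $f=0$, or $f(\vp)$ is defined by a finite sum
\begin{equation}\label{f}
\vp=\vp_0+\sum_j q_j\arcsin\sqrt{c_j/f},
\end{equation}
with nonzero rational $q_j$ and distinct nonzero $c_j$.

\begin{itemize}
\item[{\bf [T1]}] $\displaystyle V=\alpha\cot\theta+\frac{f(\vp)}{\sin^2\theta}$.

\item[{\bf [T2]}] $\displaystyle V=\alpha\tan^2\theta+\frac{f(\vp)}{\sin^2\theta}$.

These are isoperiodic potentials of the kind considered in \cite{OP,GK,GG}. They include {\bf [S3]}, {\bf [S6]}, {\bf [S7]} and {\bf [S9]}.

\item[{\bf [T3]}] $\displaystyle V=\sum_a\frac{c_a}{(a\cdot r)^2}$.

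Here $a$ runs over the positive unit roots of $A_3$, $B_3$ or $H_3$, and $c_a$ is invariant under the reflection group.

\item[{\bf [T4]}] $\displaystyle V=\sum_{i=1}^3(c_iC_i+b_iM_i),\quad
C_i=\frac{s_j^2+s_k^2-s_i^2}{s_js_k},\quad M_i=\frac{\Delta}{s_js_k(s_j-s_k)^2}$.

Here $\{i,j,k\}=\{1,2,3\}$,
\[
s_1^2=(\xi-2)(\eta-2),\qquad s_2^2=(\xi+2)(\eta+2),\qquad s_3^2=16,
\]
and $\Delta=4s_j^2s_k^2-(s_j^2+s_k^2-s_i^2)^2=-16v^2$. Whenever $b_i\ne0$ we require $b_j=b_k$ and $c_j=c_k$. Each $C_i$ equals $\pm2i\cot\theta$, with $\theta$ measured from the point $s_j=s_k=0$. When all $b_i$ vanish this is {\bf [S8]}.
\end{itemize}

We shall also show that the following potentials, which are not tame, are superintegrable.
\begin{itemize}
\item[{\bf [W1]}] $\displaystyle V=\frac{\alpha z(1-9z^2)}{(x-iy)^5}$.
\item[{\bf [W2]}] $\displaystyle V=\frac{\alpha(1-4z^2)(1-16z^2)}{(x-iy)^6}+\frac{\beta z}{(x-iy)^3}$.
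\end{itemize}

\section{Limits and periods}

In this section and the next two, $V$ is superintegrable. We use three standard facts.
\begin{itemize}
\item The parts of a constant that are even and odd in the momenta are again constants.
\item The leading term of a constant is a polynomial in the $J_i$. Hence the constants of order at most $d$ form a space of dimension $O(d^3)$, and any four constants are algebraically dependent.
\item The coefficients of a constant satisfy a linear system of finite type. They continue analytically along every path on the sphere along which $V$ does.
\end{itemize}
In the Appendix we prove that $V$ and all its constants are algebraic functions. That proof uses only Lemmas \ref{zig} and \ref{mel}, which do not depend on it.

\begin{lemma}[Ziglin]\label{zig}
Let $\delta,F_1,\dots,F_m$ be functionally independent holomorphic functions near an irreducible hypersurface $\delta=0$ on which $d\delta\not\equiv0$. Then $\C[F_1,\dots,F_m,\delta^{-1}]$ contains $m$ holomorphic functions whose restrictions to $\delta=0$ are algebraically independent. If $F_1$ has nonconstant restriction, it may be kept as one of them.
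\end{lemma}

\begin{proof}
Suppose the restrictions satisfy a relation $P=0$, chosen of least degree. Replace some $F_j$ occurring in $P$ by $P(F_1,\dots,F_m)/\delta$. This lowers the order of vanishing of $d\delta\wedge dF_1\wedge\dots\wedge dF_m$ along $\delta=0$, so the process stops.
\end{proof}

The process preserves polynomiality in the momenta. We mostly apply it to Hamiltonians $K_\delta$ obtained from $H$ by rescaling algebraic coordinates, momenta and time, after passing to a root of $\delta$ if necessary. It gives three constants of $K_\delta$ with functionally independent algebraic limits. In particular, the generic trajectories of $K_0$ are algebraic curves.

The time $\tau$ is complex. A {\it cycle} is a closed path on a generic trajectory along which all functions under consideration return to their initial branches. For algebraic functions, a multiple of any closed path is a cycle.

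\begin{lemma}\label{mel}
Suppose $K_\delta$ has three constants with independent limits. Then a cycle of $K_0$ deforms to a closed path on every nearby trajectory of $K_\delta$. If $K'_\delta$ is another such family and $K_\delta-K'_\delta=\delta^mW+o(\delta^m)$ with $m>0$, then $\oint W\,d\tau$ is locally constant on each energy surface of $K_0$.
\end{lemma}

\begin{proof}
Follow a nearby trajectory along the same path in complex time. It returns near its starting point with the same values of the three constants, so a small change of time closes it. By Stokes' theorem the action $\oint p\,dq$ is the same for all these paths at a given energy. Corresponding paths for $K_\delta$ and $K'_\delta$ at that energy can be taken $O(\delta^m)$ apart. By the first variation formula their actions differ by $-\delta^m\oint W\,d\tau+o(\delta^m)$.
\end{proof}

Taking $K_\delta=J^2+\delta^2V$ and $K_\delta'=J^2$, we see that $V$ has {\it constant periods}: if $ds$ is arc length, then $\oint V\,ds$ does not change when the geodesic is varied.

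To compute periods we use the Pochhammer loop, which is the commutator of loops about two points $t_1,t_2$. For this loop
\begin{equation}\label{beta}
\oint(t-t_1)^\alpha(t-t_2)^\beta dt=
\frac{c\,(t_1-t_2)^{\alpha+\beta+1}}{\Gamma(-\alpha)\Gamma(-\beta)\Gamma(\alpha+\beta+2)},\qquad c\neq0.
\end{equation}

\begin{lemma}\label{euler}
Let $h$ be algebraic and $\mu\in\Q\setminus\Z$. Suppose that $(t-t_0)^\mu h(t)\,dt$ has zero periods for all $t_0$ in an open set. Then $h$ is a finite sum
\[
h=P(t)+\sum_i\sum_{j\ge0}c_{ij}(t-t_i)^{-\mu-2-j}
\]
with $P$ a polynomial. If the periods are merely independent of $t_0$, the same holds with $j\ge-1$.
\end{lemma}

\begin{proof}
By analytic continuation we may take $t_0$ near a singular point $t_i$ of $h$. Apply (\ref{beta}) term by term to the Puiseux series there. Each exponent must be a nonnegative integer or of the form $-\mu-2-j$. Now cut the plane along disjoint rays from the $t_i$, choose a branch of $h$, and subtract its finitely many singular terms. The remainder has no jump across the cuts. It is entire and algebraic, hence a polynomial. For the last statement, differentiate in $t_0$.
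\end{proof}

For example, let $g(n)$ be algebraic and nonconstant, and suppose that $\int dn/\sqrt{E-g}$ is algebraic for generic $E$. Taking $g$ as the variable gives
\begin{equation}\label{time}
n=P(g)+\sum_i\sum_{j\ge0}c_{ij}(g-g_i)^{-1/2-j}.
\end{equation}
Thus $g$ has no critical point at finite $n$. Moreover, $g=cn^{-k}$ with $k>0$ is possible only for $k=2/(2j+1)$.

\section{Singularities of the potential}

\begin{lemma}\label{curves}
{\rm (a)} Near a generic point of $Q$, every branch of $V$ is holomorphic on $\PP^2$ and constant on $Q$.

{\rm (b)} All singular curves of $V$ are lines.

{\rm (c)} Along a non-null line $a\cdot r=0$, a branch of $V$ either has all exponents greater than $-1$, or equals $c/(a\cdot r)^2$ plus a holomorphic function, with $c$ a nonzero constant. In the second case the branch is invariant under reflection in the line, and we call the line a {\rm mirror}.
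\end{lemma}

\begin{proof}
(a) Suppose $V\sim h(u)v^{-l}$ with $l>0$. Scaling $(u-u_0,v)$ gives $K_0=v^2(p_u^2-p_v^2)+cv^{-l}$. On its trajectories $du=\pm p_u\,dv/\sqrt{p_u^2-g}$, where $g=Ev^{-2}-cv^{-l-2}$. This $g$ has a critical point, contrary to (\ref{time}). So $V$ is bounded.

On the geodesic $u=u_0+\delta t$, $v^2=\delta^2(t^2-1)$ we have $ds=i\,dt/(t^2-1)$. By (\ref{beta}), the first term $h(u)v^\nu$ of $V$ with $\nu\notin2\Z$ would give a period of exact order $\delta^\nu$. Hence $V$ is holomorphic in $u$ and $v^2$. The residue at $t=1$ then shows that $V$ is constant on $v=0$.

(b) A curve on the sphere that is not a null line is non-null at a generic point. Take algebraic coordinates $t,n$, centred and orthonormal there, in which the curve is $n=0$. If $V\sim h(t)n^{-k}$ with $k>0$, scaling gives $K_0=p_t^2+p_n^2+cn^{-k}$. By (\ref{time}),
\begin{equation}\label{k}
k\in\{2,\tfrac23,\tfrac25,\dots\}.
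\end{equation}
Suppose the curve is singular for $V$ and is not a geodesic. Let $\mu$ be the first exponent that is not a nonnegative integer. On geodesics close to the tangent, $n$ is a unit times $(t-t_1)(t-t_2)$. We obtain a period of exact order $(t_1-t_2)^{2\mu+1}$, from a residue if $\mu=-2$ and from (\ref{beta}) otherwise. Since $\mu\ne-\frac12$ by (\ref{k}), this period is not constant.

(c) By (\ref{k}) we need only consider $k=2$. Choose coordinates in which the reflection is $n\to-n$, and compare $V(t,n)$ with $V(t,e^{i\pi}n)$. If they differ, the difference starts with a term $h(t)n^\nu$, where $\nu>-2$ and $\nu\notin2\Z$. The trajectories of $K_0$ are $n^2=4E_1\tau^2+c/E_1$, with $E_1=E-p_t^2$. By (\ref{beta}), $\oint n^\nu d\tau$ is a nonzero multiple of $E_1^{-1-\nu/2}$, contrary to Lemma \ref{mel}. So $V$ is even and meromorphic.

Write $V=c(t)/(a\cdot r)^2+O(1)$. On a geodesic crossing the line at angle $\chi$, the residue of $V\,ds$ is proportional to $c'(t)\cos\chi/\sin^2\chi$. Hence $c'=0$.
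\end{proof}

The next estimate completes the proof of part (a) of the Theorem.

\begin{lemma}\label{bound}
$\sum_e\min(k_e,1)<2$.
\end{lemma}

\begin{proof}
Fix a generic energy $E$, so that $p_\xi p_\eta=U:=(E-V)/v^2$. A constant becomes a Laurent polynomial $F=\sum F_jp_\xi^j$ satisfying
\begin{equation}\label{rec}
\partial_\eta F_{j-2}+U^{1-j}\partial_\xi(U^jF_j)=0.
\end{equation}
Its top coefficient $F_d$ depends only on $\xi$. Likewise the top coefficient of $F$ as a Laurent polynomial in $p_\eta$ is a function $b(\eta)$.

Interchanging $\xi$ and $\eta$ by a small half-turn about $v=0$ fixes $V$ and the $J_i$. It acts on the constants of bounded order by a unipotent map of finite order, hence trivially. So $-d\le j\le d$, and $F_d$ agrees with $b$ near $\xi=\eta$. This remains true after $\xi$ is carried along any path with $\eta$ fixed, which does not change $b$. Therefore $F_d$ is single valued. It defines a rational section $F_d\,\partial_\xi^{\,d}$ of a line bundle of degree $2d$ on $\PP^1$.

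Let $k=k_e$ and choose coordinates with $e=0$. On a suitable branch $U\sim\xi^{-k}h(\eta)$. Give $\xi$ weight $1$ and $p_\xi$ weight $-(k+1)/2$. The part of $F$ of lowest weight satisfies (\ref{rec}) with $U=\xi^{-k}h$. Its lowest power $p_\xi^j$ therefore has a coefficient of the form $\xi^{kj}c(\eta)$. So the lowest weight is $j(k-1)/2\ge-d|k-1|/2$, and
\[
\operatorname{ord}_eF_d\ge\tfrac d2(k+1)-\tfrac d2|k-1|=d\min(k_e,1).
\]
If the sum in the lemma were at least $2$, then $F_d$ would be determined up to a factor. The constants of degree at most $d$ on $H=E$ would then span a space of dimension at most $d+1$. But the monomials in two independent constants give quadratic growth.
\end{proof}

{\it From here to the end of Section \ref{cases}, $V$ is tame.} We call an algebraic function on $\PP^2$ {\it admissible} if it is singular only along lines and has constant periods. Besides $V$, the function $f/\sin^2\theta$ with $f$ as in (\ref{f}) is admissible. Indeed $ds/\sin^2\theta$ is a multiple of $d\vp$ on each geodesic, and $f\,d\vp$ has an algebraic primitive.

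\begin{lemma}\label{unique}
An admissible function $R$ that vanishes on $Q$ and has all exponents greater than $-1$ is zero.
\end{lemma}

\begin{proof}
On a line $r=r_0+tr_1$ in homogeneous coordinates, $ds=c\,dt/(r\cdot r)$, where $c^2=(r_0\times r_1)\cdot(r_0\times r_1)$. The differential $R\,dt/(r\cdot r)$ has no poles on its compact Riemann surface. This holds both for a generic line and for a generic tangent to $Q$. As the line tends to such a tangent, $c\to0$. So the constant periods are zero, and a holomorphic differential with zero periods vanishes.
\end{proof}

After one blow-up at a point of $\PP^2$, the singular lines have normal crossings, and $V$ has convergent Puiseux expansions in two variables at the crossings. Thus each branch is a sum of homogeneous algebraic terms at the point. Their exponents along lines through the point are exponents of $V$. At a point off $Q$ we use spherical coordinates centred there and expand in $\rho=\sin\theta$.

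\begin{lemma}\label{points}
{\rm (a)} At a point off $Q$, all terms of $V$ have degree at least $-2$. The term of degree $-2$ is $f(\vp)/\rho^2$, where $f=0$ or $f$ is as in {\rm(\ref{f})}.

{\rm (b)} At a point of $Q$, all terms have degree at least $-1$, and the term of degree $-1$ is rational.
\end{lemma}

\begin{proof}
(a) Let $\rho^\kappa f(\vp)$ be the leading term, and suppose $\kappa<-2$. Periods on geodesics at distance $\delta$ from the point start at order $\delta^{\kappa+1}$. Hence $\rho^\kappa f\,ds$ has zero periods on straight lines in the tangent plane. It also has no poles, because $V$ is tame and the mirrors contribute poles only in degree $-2$. So $f=0$, a contradiction.

If $\kappa=-2$, tameness gives $f\to0$ as $\vp\to\pm i\infty$ on every branch. Scaling gives $K_0=p_\rho^2+A/\rho^2$, where $A=p_\vp^2+f$. The trajectories with $K_0=1$ and $A=L^2$ are
\begin{equation}\label{traj}
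\rho\cos(\psi-\psi_0)=L,\qquad d\psi=\frac{d\vp}{\sqrt{1-f/L^2}},\qquad d\tau=\frac{\rho^2d\psi}{2L}.
\end{equation}
They are algebraic, so the periods of $d\psi$ lie in $\pi\Q$ and do not depend on $L$. With $w=1/f$, Lemma \ref{euler} gives
\[
w^{1/2}\frac{d\vp}{dw}=P(w)+\sum_i\sum_{j\ge0}c_{ij}(w-w_i)^{-1/2-j}.
\]
Since $\vp$ is finite for finite $w$, only $j=0$ and $w_i\ne0$ occur. Since $e^{i\vp}$ is algebraic in $w$, the form $i\,d\vp$ has simple poles with rational residues. Hence $P=0$, and integration gives (\ref{f}) with all sums $\sum\pm q_j$ rational.

(b) Put the point at $\xi=\eta=\infty$, and let $\kappa\le-1$ be the least degree. The leading term is $(\xi\eta)^{-\kappa}g(u)$. Use the blow-up coordinates $X=u/(\xi\eta)$ and $Y=1/u$. The exceptional curve is $X=0$, the null line is $Y=0$, and $Q$ is $X=4Y$. On any branch over $u=\infty$,
\[
V=\sum c_{ab}X^aY^b,\qquad a\ge\kappa,\quad b>-1.
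\]
Now $V$ is constant on $X=4Y$ for every choice of the fractional powers. So a term $X^\kappa Y^b$ with $\kappa+b\ne0$ must be accompanied by a term $X^{\kappa+j}Y^{b-j}$ with $j$ a positive integer. This forces $b>0$, which also holds if $\kappa+b=0$. Hence $g=o(u^\kappa)$, and in particular $g=o(1/u)$, as $u\to\infty$.

Translating $v$ by $1/\delta$ and rescaling the momenta gives $K_0=p_u^2-p_v^2+cg(u)$. So $g$ satisfies (\ref{time}), and its decay leaves only $g=c'/(u-u_0)^2$. Then $u=u_0$ is a mirror, with pole term proportional to $v^2/(u-u_0)^2$. This gives $\kappa=-1$.
\end{proof}

Finally, a branch line forces a strong singularity at one of its points.

\begin{lemma}\label{axis}
Let $R$ be admissible, and let $\mu$ be the least non-integer exponent of a branch of $R$ along a line $\ell$. If $\ell$ is null, assume $\mu\ne-\frac12$. Take affine coordinates $r=r_0+tr_1+nr_2$ in which $\ell$ is $n=0$ and $t=\infty$ is a generic point of $\ell$. Then the coefficient of $n^\mu$ in $R/(r\cdot r)$ is
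\[
h(t)=\sum_i\sum_{j\ge0}c_{ij}(t-t_i)^{-\mu-2-j}.
\]
\end{lemma}

\begin{proof}
On the line $n=\delta(t-t_0)$ we have $ds=c\,dt/(r\cdot r)$. Here $c$ is an invertible power series in $\delta$, multiplied by $\delta^{1/2}$ if $\ell$ is null. In a period, the coefficient of $\delta^\mu$, respectively $\delta^{\mu+1/2}$, is a nonzero multiple of $\oint(t-t_0)^\mu h\,dt$. It must vanish, so Lemma \ref{euler} applies. The polynomial part is zero because $t^{\mu+2}h$ is holomorphic at infinity.
\end{proof}

Thus at each point $t_i$ off $Q$, the function $R$ has a term of degree at most $-2$ that is branched along $\ell$. If $\ell$ is non-null and $t_i$ lies on $Q$, there is such a term of degree at most $-1$.

\section{Completeness of the list}\label{cases}

Fix a point off $Q$ and a branch of $V$ there. Let $f$ be as in Lemma \ref{points}(a), and put
\[
R=V-f(\vp)/\sin^2\theta .
\]
We make two observations about the admissible function $R$, and then divide into cases according to the branch lines of $V$.

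First, {\it if $R$ is independent of $\vp$, then $V$ is {\bf [T1]} or {\bf [T2]}}. Indeed $R$ is then an algebraic function of $T=\cot\theta$. It is singular only at $T=0,\infty$, since the other level curves are not lines. So it is a finite sum of powers $T^\mu$. Tameness gives $\mu<2$. By Lemma \ref{curves}(c), either all $\mu>-1$, or $R$ is even with a double pole at $T=0$. A least non-integer $\mu$ would give $h=c(r\cdot r)^{-1-\mu/2}$ on the equator, contrary to Lemma \ref{axis}. Thus $R$ is $\alpha T$ or $\alpha/T^2$, up to a constant.

Second, suppose that $f\ne0$ and that $R$ does depend on $\vp$. Let $\rho^\mu g(\vp)$ be its first term with $g'\ne0$, and write $g(\vp)=G(\psi)$ on the trajectory (\ref{traj}). After scaling $\rho$ by $\delta$, we have $dA/d\tau=-2\delta^{\mu+2}\rho^\mu g'p_\vp+\cdots$. By Lemma \ref{mel}, $A$ returns to its initial value along every deformed cycle. Therefore
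\begin{equation}\label{test}
\oint G'(\psi)\cos^{-\mu-2}(\psi-\psi_0)\,d\psi=0.
\end{equation}

If $\mu$ is an integer, the residue at a zero of the cosine gives $D_\mu G'=0$. Here $D_\mu$ is a differential operator of order $\mu+1$ with constant coefficients. Its kernel is the space ${\cal T}_\mu$ of homogeneous polynomials of degree $\mu$ in cosine and sine, since these give exact differentials. If $\mu$ is not an integer, put $\zeta=e^{2i\psi}$. Lemma \ref{euler} then gives
\[
\zeta^{1+\mu/2}\,dG/d\zeta=P(\zeta)+\sum c_{ij}(\zeta-\zeta_i)^{\mu-j}.
\]
In both cases we have the following property.
\begin{itemize}
\item[$(*)$] If one branch of $G$ is holomorphic at a finite value of $\psi$, then all are.
\end{itemize}

\subsection*{Case 1: $V$ is branched along a non-null line}

By Lemmas \ref{axis} and \ref{points}, the line contains a point off $Q$ at which $f$ has a branch point at a finite value of $\vp$. We show that $R$ is independent of $\vp$ there, so that $V$ is {\bf [T1]} or {\bf [T2]}.

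By (\ref{f}), the branch point is of one of two kinds. For some integer $m\ge2$,
\[
w=f-f_0,\quad d\vp=w^{m-1}h(w)\,dw,\qquad\text{or}\qquad w=1/f,\quad d\vp=w^{m-3/2}h(w)\,dw,
\]
with $h$ holomorphic and nonzero at $w=0$. Take $L^2=f_0+\epsilon$ or $L^2=1/\epsilon$ respectively, with $\epsilon$ small, and put $w=\epsilon(1-\sigma^2)$. In both cases
\[
d\psi=c\,(\sigma^2-1)^{m-1}(1+O(\epsilon))\,d\sigma,
\]
holomorphically on any fixed disc in $\sigma$.

The polynomial $\int_1^\sigma(\sigma^2-1)^{m-1}d\sigma$ has degree $2m-1$. It vanishes to order $m$ at $1$ and does not vanish at $-1$, so it has a simple root different from $\pm1$. Hence for small $\epsilon$ there is $\sigma_*\ne\pm1$ with $\psi(\sigma_*)=\psi(1)$ and $\psi'(\sigma_*)\ne0$.

Suppose $R$ depends on $\vp$. Since $g$ is a Puiseux series in $w$, the function $G$ is holomorphic in $\psi$ at $\sigma_*$. By $(*)$ it is also holomorphic in $\psi$ at $\sigma=1$. Then $g$ is a power series in $w$, and
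\[
G=G_0+c'(\sigma-1)^N\bigl(1+b(\sigma-1)+\cdots\bigr),\qquad N>0,\quad c'\neq 0.
\]
The expansion in powers of $w$ gives $b=\frac N2+O(\epsilon)$. Since $m\ge2$, the expansion in powers of $\psi-\psi(1)$ gives $b=\frac N2\cdot\frac{m-1}{m+1}+O(\epsilon)$. This is a contradiction.

\medskip
In the remaining cases $V$ is branched only along null lines. Let $B\subset Q$ be the set of those $e$ for which $\ell_e$ is a branch line. Reflection in a mirror permutes the branches of $V$, so it preserves $B$ and the numbers $k_e$.

Every nonzero $f$ is now meromorphic in $\vp$, periodic, even about each of its double poles, and decaying at $\pm i\infty$. So its poles are equally spaced, and Liouville's theorem gives
\begin{equation}\label{PT}
f=\frac{\alpha}{\sin^2\omega(\vp-\vp_0)}+\frac{\beta}{\cos^2\omega(\vp-\vp_0)},
\qquad \alpha\ne0,\quad\alpha\ne\beta.
\end{equation}
Here $\omega$ is a positive rational number and $\pi/\omega$ is the least period. The least exponent of $f/\rho^2$ along each of the two null lines through the point is $\omega-1$.

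\subsection*{Case 2: $B$ has at most one element}

The complement of a line is simply connected, so $V$ is rational on $\PP^2$. Its only poles are mirrors. Hence $V=\sum c_a/(a\cdot r)^2$ plus a constant. The reflections permute the mirrors and preserve the coefficients. A finite set of involutions that is closed under mutual conjugation generates a finite group (Dicman's lemma). This group is conjugate to a real reflection group. If it is irreducible of rank three we obtain {\bf [T3]}. Otherwise every mirror passes through one point or is the equator of that point. Then $R$ is independent of $\vp$, and we obtain {\bf [T2]}.

\subsection*{Case 3: $B$ has two elements}

Centre the coordinates where the two branch lines meet. Each mirror passes through this point or is its equator. Any branch can be followed along a line $\vp=\text{const}$ up to the centre, so $R$ has no poles on such lines. The coefficient of a pole of $R$ on the equator is constant, and $R$ is constant on $Q$. Thus $\partial_\vp R$ satisfies the hypotheses of Lemma \ref{unique} and vanishes. Again $V$ is {\bf [T1]} or {\bf [T2]}.

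\subsection*{Case 4: $B$ has at least three elements}

The reflections in mirrors generate a group $\cal G$ of M\"obius transformations of $Q$. It preserves $B$, so it is finite.

\medskip\noindent{\it Step 1: $k_e\ge\frac12$ for every $e\in B$.}
Suppose $k_e<\frac12$. Call a point of $\ell_e\setminus Q$ an {\it axis} if some branch of $V$ has $f$ of the form (\ref{PT}) there, with $\omega\notin\Z$. Apply Lemma \ref{axis} to $V$. No $t_i$ is the point $e$, because $V$ is branched only along $\ell_e$ near $e$, which makes $h$ meromorphic there. So there is an axis on $\ell_e$.

At an axis $\omega>\frac12$, so the poles $\vp_0$ and $\vp_0+\pi/\omega$ lie on distinct mirrors. Hence $\cal G$ contains a nontrivial rotation about the axis. The stabilizer of $e$ in $\cal G$ is cyclic, and its nontrivial elements have a common second fixed point $e'$. The axis must therefore be $\ell_e\cap\ell_{e'}$, and it is the only one on $\ell_e$. By reflection, $k_{e'}=k_e$ and it is also the only axis on $\ell_{e'}$.

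Form $R$ at this axis. We claim that it is holomorphic there. Suppose it is branched along $\ell_e$ near the axis, and consider a point $t_i$ given by Lemma \ref{axis}. As before, this point is not $e$. It is not the axis, where the terms of $R$ have degree greater than $-2$. At any other point of $\ell_e$ the terms of $f/\sin^2\theta$ have degree greater than $-\frac12$, so that point would be a second axis. This is impossible, and the same applies to $\ell_{e'}$. So $R$ has neither branching nor poles along any line through the axis, which proves the claim.

The function $R$ depends on $\vp$, since {\bf [T1]} and {\bf [T2]} have at most two null branch lines. Its first such term $\rho^\mu g$ has $g\in{\cal T}_\mu$. Also $\mu\ge2$, since $R$ is invariant under two distinct reflections. With $\Phi=\int f\,d\vp$, equation (\ref{traj}) gives for large $L$
\[
G=g-\frac{g'\Phi}{2L^2}+O(L^{-4}).
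\]
If $\mu$ is even, (\ref{test}) gives $(g'\Phi)'\in{\cal T}_\mu$. Since $g'\Phi$ is periodic, $g'\Phi\in{\cal T}_\mu$.

If $\mu$ is odd, the earlier terms of $R$ are even in $\rho$, so $K_\delta-K_{-\delta}=2\delta^{\mu+2}\rho^\mu g+\cdots$. By Lemma \ref{mel} and (\ref{traj}), $L^{\mu+1}D_\mu G$ is a constant independent of $L$. Since $\mu\ge3$, we again get $g'\Phi\in{\cal T}_\mu$.

In both cases $\Phi$ is a quotient of two elements of ${\cal T}_\mu$. So $f$ has period $\pi$, contrary to $\omega\notin\Z$. This completes Step 1.

By Lemma \ref{bound}, $B$ now has exactly three elements $e_1,e_2,e_3$. We move them to $2,-2,\infty$, so that the branch lines are $\ell_i=\{s_i^2=0\}$ in homogeneous coordinates $s_1^2,s_2^2,s_3^2$. The only possible mirrors are the lines $m_i=\{s_j^2=s_k^2\}$. The line $m_i$ joins $e_i$ to $\ell_j\cap\ell_k$.

\medskip\noindent{\it Step 2: $V$ is rational in $s_1,s_2,s_3$.}
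The complement of a triangle has abelian fundamental group. So $V$ is a finite sum $\sum V_\lambda$, where a turn about $\ell_i$ multiplies $V_\lambda$ by $\exp(2\pi\sqrt{-1}\,\lambda_i)$. Here $\lambda\in(\Q/\Z)^3$ and $\lambda_1+\lambda_2+\lambda_3=0$. Each $V_\lambda$ is a linear combination of branches of $V$. It is therefore admissible and constant on $Q$, and its poles have constant coefficients.

Suppose $V_\lambda\ne0$ and $2\lambda\ne0$. A loop in $Q$ about $e_i$ turns twice about $\ell_i$, so $V_\lambda$ vanishes on $Q$. By Lemma \ref{unique} it has a pole, say on $m_1$. A loop in $m_1$ about $e_1$ shows that $\lambda_1=0$, and hence $2\lambda_2\ne0$.

At the vertex $\ell_2\cap\ell_3$, a turn about $\ell_2$ changes $\vp$ by $\pi$. So $f$ at this vertex does not have period $2\pi$, that is, $2\omega\notin\Z$. All its poles lie on $m_1$, so $1/\omega\in\Z$. Lemma \ref{bound} gives $\frac12+2(1-\omega)<2$. Hence $\omega=\frac13$, and $k_{e_2},k_{e_3}\ge\frac23$. Then $k_{e_1}<\frac23$, so the same situation cannot arise on $m_2$ or $m_3$. Consequently every component with $\lambda_1\ne0$ has $2\lambda=0$, and thus $\lambda_2-\lambda_3=\frac12$.

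On the other hand, $f$ has poles $3\pi$ apart. So two branches of $V$ that differ by three turns about $\ell_2$ are both invariant under reflection in $m_1$. This reflection interchanges $\lambda_2$ and $\lambda_3$, so $3\lambda_2=3\lambda_3$ for every nonzero component. Hence no component has $\lambda_1\ne0$, contrary to $e_1\in B$. We conclude that $2\lambda=0$ for all components.

\medskip\noindent{\it Step 3: $V$ is {\bf [T4]}.}
In the projective plane with coordinates $s_i$, the conic $Q$ splits into the four lines $s_1\pm s_2\pm s_3=0$, and $m_i$ splits into $s_j=\pm s_k$. The function $M_i$ has the form $f/\sin^2\theta$ about the vertex $s_j=s_k=0$, with $e^{i\vp}=s_j/s_k$ and $f$ proportional to $1/\sin^2(\vp/2)$. We remove the poles of $V$ by subtracting multiples of the $M_i$ and of their images under sign changes. We remove the four values on $Q$ by subtracting a combination of $1,C_1,C_2,C_3$. By Lemma \ref{unique} nothing remains.

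A pole on $s_j=\pm s_k$ makes $V$ invariant under $s_j\leftrightarrow\pm s_k$. Both signs cannot occur for one pair, since $V$ would then be unbranched along $\ell_i$. If two pairs occur, the symmetry determines the sign for the third. So after changing signs of the $s_i$, only poles on $s_j=s_k$ occur. The invariance gives exactly the conditions in {\bf [T4]}.

\subsection*{The real sphere}

Let $V$ be real. Complex conjugation permutes its branches and acts on $Q$ without fixed points. So the numbers $k_e$ occur in equal pairs, and Lemma \ref{bound} shows that $V$ is tame. Also $B$ has an even number of elements, which excludes Case 4.

If $V$ is not rational, it is {\bf [T1]} or {\bf [T2]} and has at least two branch lines. They meet at the point $\theta=0$, which is therefore real. If $V$ is rational, its reflection group and complex conjugation generate a finite group. This group fixes a point of the hyperbolic space $SO(3,\C)/SO(3,\mathbb R)$. Conjugation fixes only the base point, so the reflections are real. This proves the necessity in parts (b) and (c) of the Theorem.

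\section{The constants of the motion}

The potentials {\bf [T1]}--{\bf [T4]} are tame by inspection. We now show that they, and also {\bf [W1]} and {\bf [W2]}, are superintegrable. For a real potential, real constants are obtained by taking real and imaginary parts.

\medskip\noindent{\bf [T1], [T2].}
For $f=0$ these are {\bf [S6]} and {\bf [S3]}. Otherwise $A=p_\vp^2+f=L^2$ is a constant. Put $T=\cot\theta$, $d\psi=L\,d\vp/p_\vp$, and
\[
Z=(L^2T+\tfrac\alpha2+iLp_\theta)^2\qquad\text{or}\qquad Z=(LT+ip_\theta)^2-\alpha/T^2
\]
respectively. Hamilton's equations give $dZ=2iZ\,d\psi$. Let $\chi_j=\arcsin\sqrt{c_j/f}$, with signs chosen so that $q_j>0$. Then $Y_j=L\cos\chi_j-ip_\vp\sin\chi_j$ satisfies $d\log Y_j=-iL\,d\chi_j/p_\vp$. If $N$ is a common denominator of the $q_j$, it follows that
\[
Z^N\prod_jY_j^{2Nq_j}=F_1+LF_2
\]
is conserved for both signs of $L$, where $F_1,F_2$ are polynomial in the momenta. The left side is not invariant under the flow of $A$. So one of the constants $F_1,F_2$ is independent of $H$ and $A$.

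\medskip\noindent{\bf [T3].}
Superintegrability here is known; compare \cite{HLNS}. We include a short proof because we need the dependence on the couplings. Take any finite reflection group in three dimensions, possibly reducible. For each homogeneous invariant polynomial $I$ of degree $d$, the Hamiltonian $p\cdot p+\sum c_a/(a\cdot r)^2$ on $\C^3$ has a constant with leading term $I(p)$. This constant is polynomial in $p$ and the $c_a$, and homogeneous of degree $d$ when $p$ and $r$ have degrees $1$ and $-1$ \cite{HEC,ETI}.

With $D=r\cdot p$, that Hamiltonian is $(D^2+H)/(r\cdot r)$. The constant is $(r\cdot r)^{-d/2}P(D)$, where $P$ is a polynomial whose coefficients are functions on the phase space of the sphere. At zero energy $D^2=-H$, and $P(D)$ varies as $e^{2dD\tau}$ under the flow of $H$. So $P(D)P(-D)$, with $D^2=-H$, is a polynomial constant for $H$. Its leading term is a nonzero multiple of
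\[
(J^2)^d\,I(e)I(e')/(e-e')^{2d},
\]
where $e,e'$ are the points at which the geodesic meets $Q$. Two invariants of equal degree whose ratio is nonconstant on $Q$ give leading terms that, together with $J^2$, are independent.

\medskip\noindent{\bf [T4].}
Take a second sphere $X_1^2+X_2^2+X_3^2=1$ with null coordinates $\tilde\xi,\tilde\eta$. Put $\xi=\tilde\xi^2+\tilde\xi^{-2}$ and $\eta=\tilde\eta^2+\tilde\eta^{-2}$. By (\ref{null}) we may take the $s_i$ proportional to $1-X_i^2$. Factorizing $\xi-\eta$ in $\partial_{\tilde\xi}\partial_{\tilde\eta}\log(\xi-\eta)$ shows that the first metric is $\Lambda=1-\sum X_i^{-2}$ times the second. Substitution gives
\[
\Lambda C_i=2\Lambda-4+\frac4{X_i^2},\qquad
\Lambda M_i=-\frac8{(X_j-X_k)^2}-\frac8{(X_j+X_k)^2}.
\]
Thus $K=\Lambda(H-E)$ is a Calogero--Moser Hamiltonian on the second sphere, of type $A_1^3$, $A_1\times B_2$ or $B_3$. Its couplings and additive constant are affine in $E$. It has two further independent constants, polynomial in the momenta and in $E$. Regard $E$ as a variable and apply Lemma \ref{zig} with $\delta=K$. We may then assume that these constants and $E$ are independent on $K=0$. Setting $E=H$ gives the required constants for $H$.

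\medskip\noindent{\bf [W1], [W2].}
Let the unit vector $a$ have spherical angles $\theta,\vp$, and put $T=\cot\theta$ and $w=\xi\eta$. Then
\[
\frac1{(a\cdot r)^2}=v^2(1+T^2)\sum_{n\ge0}e^{-i(n+2)\vp}P_n,
\]
where $P_n$ is the part of $(1+Tu-w)^{-2}$ of degree $n$ in $\xi,\eta$. In particular
\[
P_1=-2Tu,\qquad P_3=-4T^3u^3-6Tuw,\qquad P_4=5T^4u^4+12T^2u^2w+3w^2.
\]

For $H_3$, put a five-fold axis along $z$. The roots form three orbits of five. If $\gamma$ is the golden ratio, two have $(T,e^{5i\vp})=(\gamma,1)$ and $(\gamma^{-1},-1)$, and the third has $T=0$. The first surviving term of the potential has $n=3$. It is proportional to $v^2u(2u^2+w)=\frac14v^2u(9u^2-v^2)$.

For $B_3$, put a three-fold axis along $z$. Three roots have coupling $c_1$ and $(T,e^{3i\vp})=(1/\sqrt2,1)$. The other six have coupling $c_2$. Three of them have $(T,e^{3i\vp})=(\sqrt2,-1)$, and three have $T=0$ and $e^{6i\vp}=-1$. Only $n=1,4,7,\dots$ survive. The term $n=1$ is a nonzero multiple of $(c_1-4c_2)v^2u$. For $c_1=4c_2$ the term $n=4$ is
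\[
\tfrac92c_2v^2(45u^4+72u^2w+16w^2)=\tfrac92c_2v^2(4u^2-v^2)(16u^2-v^2).
\]

Now apply the isometry $(\xi,\eta)\to(\delta\xi,\delta\eta)$. For $H_3$ take the coupling proportional to $\delta^{-5}$. For $B_3$ take $c_2$ proportional to $\delta^{-6}$ and $c_1-4c_2$ proportional to $\delta^{-3}$. Since $v=2/(x-iy)$ and $u=zv$, the limits as $\delta\to0$ are {\bf [W1]} and {\bf [W2]}. They are superintegrable by Lemma \ref{zig}.

\section{Conclusions}

On the real sphere the classification is complete for constants of every order. A superintegrable potential either separates in spherical coordinates, with the explicit form {\bf [T1]} or {\bf [T2]}, or belongs to the reflection group of a regular polyhedron.

On the complex sphere the only other tame potentials are {\bf [T4]}. Any superintegrable potential outside our list has exactly one null line with $k_e\ge1$. That class contains {\bf [S1]}, {\bf [S2]}, {\bf [S4]}, {\bf [S5]} and the contractions {\bf [W1]}, {\bf [W2]}. Its classification remains open. We have not found {\bf [W1]}, {\bf [W2]}, or {\bf [T4]} with all $b_i\ne0$, in the literature.

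\appendix
\section{Superintegrable potentials are algebraic}

Let $V$ be nonconstant. Apply Lemma \ref{zig} to the scaling of the momenta, using weighted homogeneous relations. This gives constants $F,G$ of definite parity whose leading terms, together with $J^2$, are independent. Then $N=\{F,G\}\ne0$, and the field ${\cal F}=\C(H,F,G,N)$ is a finite extension of $\C(H,F,G)$. The form $\Omega=dH\wedge dF\wedge dG/N$ is, up to sign, the wedge product of $dH$ and the symplectic form. So it is holomorphic and nonzero wherever $p\ne0$.

\medskip\noindent{\it Step 1: $V$ is not a function of one null coordinate.}
Suppose $V=V(\eta)$ for $\eta$ in a disc. Then $F$ and $G$ extend to all $\xi\in\PP^1\setminus\{\eta\}$, a simply connected domain in $(\xi,\eta)$. So Lemma \ref{mel} applies to a small loop on a geodesic about a point $e$ where it meets $Q$. The period of $V\,ds$ is a fixed nonzero multiple of $V(e)$. Hence $V$ is constant, a contradiction.

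\medskip\noindent{\it Step 2: if $\Sigma$ is a component of $N=0$ that meets the generic cotangent plane in a curve, then three elements of $\cal F$ are holomorphic with independent differentials at generic points of $\Sigma$.}
The hypersurface $\Sigma$ is invariant under the flow. Write $\Sigma_m$ for its curve over a point $m$ of the sphere. Choose $f_1\in\cal F$ with least positive order of vanishing $l$ along $\Sigma$. By minimality, the proof of Lemma \ref{zig} works with $\delta=f_1$. It gives $f_2,f_3\in\cal F$ with algebraically independent restrictions to $\Sigma$.

Suppose that all restrictions to $\Sigma$ of elements of $\cal F$ were functions of $f_2$. If $f_2$ were nonconstant on $\Sigma_m$, then $f_3$ would be an algebraic function of $f_2$, which it is not. So $f_2|_\Sigma$ is locally a function of position, and all velocities in $\Sigma_m$ are tangent to its level curve. Thus $\Sigma_m$ is a line through the origin. As $H$ is constant on it, this line is null, say $p_\xi=0$. Invariance of $\Sigma$ then gives $V_\xi=0$, contrary to Step 1.

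We may therefore choose $f_2,f_3$ with functionally independent restrictions. Then $df_1\wedge df_2\wedge df_3$ vanishes to order $l-1$. It equals $\Omega$ times an element of $\cal F$, so $l$ divides $l-1$. Hence $l=1$.

\medskip\noindent{\it Step 3: the coefficients are algebraic.}
Let $c(m)$ be the vector of non-leading coefficients of $H,F,G,N$ at $m$. Let $\cal M$ be the Zariski closure of the graph of $c$. The algebraic relation between $H,F,G,N$ holds on ${\cal M}\times\C^2$, so the elements of $\cal F$ are rational functions there. We must show that $\dim{\cal M}=2$.

Suppose not. For generic $m$, the point $(m,c(m))$ is a smooth point of $\cal M$, and there is a nonzero tangent vector $\partial$ there that annihilates the coordinates of $m$. By parity, $\partial H,\partial F,\partial G$ are polynomials in $p$ of degree at least two less than $H,F,G$.

Let $X$ be the Hamiltonian vector field. Along the cotangent plane at $m$, the equations
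\[
YH=\partial H,\qquad YF=\partial F,\qquad YG=\partial G
\]
determine a phase space vector $Y$ modulo $X$, rational in $p$. Since $\cal F$ is a finite extension, $Yf=\partial f$ for $f\in\cal F$. Modulo $X$, the vector $Y$ is regular where $N\ne0$ and $p\neq0$.

It is also regular at generic points of each $\Sigma_m$. To see this, write the functions $f_i$ of Step 2 as quotients of coprime polynomials in $p$ over the function field of $\cal M$. These polynomials remain coprime at $(m,c(m))$ for generic $m$. So the denominators do not vanish identically on $\Sigma_m$, and the $Yf_i=\partial f_i$ are regular there. Thus $Y$ is regular modulo $X$ outside a finite set.

Let $p\to\infty$ in a generic direction. The leading terms of $H,F,G$ are independent, so $Y$ can be chosen with position part $O(|p|^{-2})$ and momentum part $O(|p|^{-1})$. The determinant of the position parts of $Y$ and $X$ is a rational function of $p$, regular outside a finite set, and hence a polynomial. It is $O(|p|^{-1})$, so it vanishes. Subtracting a multiple of $X$, we can therefore make the position part of $Y$ zero. The momentum part is then a polynomial that is $O(|p|^{-1})$, so it vanishes too. Hence $\partial$ annihilates $H,F,G,N$, contrary to $\partial\ne0$.

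Thus $V,F,G$ are algebraic. Every other constant is algebraic over $\C(H,F,G)$, and so is algebraic as well.

\end{document}
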